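\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mbf}{\boldsymbol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Po}{Po}

\begin{document}
\title[Multilinear Averages along Many Linear Forms]{Multilinear Averages of Multiplicative Functions along Many Linear Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda$ be the Liouville function, and let $L_1,\ldots,L_k$ be affine linear forms with small coefficients, no two of which are parallel. We prove that for $\mbf n$ chosen at random in $[x]^l$, the vector
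$$(\lambda(L_1(\mbf n)),\ldots,\lambda(L_k(\mbf n)))$$
is close to uniformly distributed in total variation whenever $k\le(\log x)^c$. This range is optimal apart from the value of $c$, whereas Gowers norms give no information once $k$ exceeds a constant multiple of $\log\log x$. In their place we use an inverse theorem whose bounds are \emph{polynomial} in the number of forms.

As an application, almost all of the $2^k$ sign patterns of length $k$ occur for $\lambda$ on arithmetic progressions below $\exp(k^{C})$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main Theorems}
Let $\mbf L=(L_1,\ldots,L_k)$ be a system of affine linear forms in $l$ variables with non-negative integer coefficients. Its \emph{height} is the largest of these coefficients. We call $\mbf L$ \emph{non-degenerate} if the linear parts of its forms are non-zero and pairwise non-proportional. Write $[x]:=\{1,\ldots,\lfloor x\rfloor\}$, let $\mb U$ be the closed unit disc, and let $\E$ denote an average. For $f_1,\ldots,f_k:\mb N\to\mb U$ put
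$$M(x;\mbf f,\mbf L):=\E_{\mbf n\in[x]^l}\prod_{1\le j\le k}f_j(L_j(\mbf n)).$$

For a \emph{fixed} non-degenerate system, Green, Tao and Ziegler \cite{GT,GTM,GTZ} proved that $M(x;\mbf f,\mbf L)\to0$ if some $f_j$ is the Liouville function $\lambda$ or the M\"obius function $\mu$. Frantzikinakis and Host \cite{FH1,FH2} treated all bounded multiplicative functions. Klurman and Mangerel \cite{KM} gave effective formulae for pretentious functions. They also gave effective bounds for non-pretentious functions along systems of complexity at most one, and applied these to sign patterns in three-term progressions. For $\lambda$ and $\mu$ and any fixed $k$, quantitative bounds are due to Tao and Ter\"av\"ainen \cite{TT}. An arbitrary power of $\log x$ can now be saved, by work of Leng \cite{Leng} and of Leng, Sah and Sawhney \cite{LSS}; see \cite[Proposition 4.1]{MTW}.

In the non-pretentious case all of these arguments pass through Gowers norms, and for a $k$-term progression the relevant norm is $U^{k-1}$. However, \emph{every} $F:\mb Z/P\mb Z\to\{-1,1\}$ satisfies $\|F\|_{U^s}^{2^s}\ge1/P$, so that $\|F\|_{U^s}\ge 1/e$ as soon as $2^s\ge\log P$. No estimate for these norms, however strong, can therefore take us beyond $k\ll\log\log x$. For a random sequence of signs, on the other hand, one expects equidistribution up to $k\asymp\log x$. Our main result reaches a fixed power of this range.

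\begin{thm}\label{MAIN}
There is an absolute constant $c>0$ such that the following holds for all large integers $x$. Let $\mbf L$ be a non-degenerate system of $k$ forms in $l$ variables with height at most $A$, where $k,l,A\le(\log x)^c$. Then
$$\sum_{\mbf\epsilon\in\{-1,1\}^k}\Big|x^{-l}\big|\{\mbf n\in[x]^l:\lambda(L_j(\mbf n))=\epsilon_j\ \forall j\}\big|-2^{-k}\Big|\le(\log x)^{-c}.$$
\end{thm}

At most $x^l$ patterns can occur, so for $l=2$ no such result holds when $k\ge3\log x$.

Theorem \ref{MAIN} follows from a result about general real multiplicative functions, for which we need two definitions.

\begin{defn}
Let $0<\kappa<1$. A function $f$ is \emph{$\kappa$-balanced at scale $Z$} if $|\E_{n\in\mc A}f(n)|\le(\log Z)^{-\kappa}$ for every arithmetic progression $\mc A\subseteq[Z]$ with at least $Z\exp(-(\log Z)^{\kappa})$ terms. A map $\Psi:\mb U^k\to[-1,1]$ is \emph{multi-affine} if it is affine over $\mb R$ in each of its $k$ variables separately.
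\end{defn}

\begin{thm}\label{GENERAL}
For each $0<\kappa<1$ there are $c,K_0>0$ with the following property. Let $K$ be an integer with $K_0\le K\le(\log x)^c$. Let $f:\mb N\to[-1,1]$ be multiplicative and $\kappa$-balanced at every scale $Z\in[e^K,x]$. Let $(L_0,\ldots,L_k)$ be a non-degenerate system in $l$ variables with height at most $A$, where $k,l,A\le K$. Then for all $g_1,\ldots,g_k:\mb N\to\mb U$ and every multi-affine $\Psi$,
$$\Big|\E_{\mbf n\in[x]^l}f(L_0(\mbf n))\,\Psi\big(g_1(L_1(\mbf n)),\ldots,g_k(L_k(\mbf n))\big)\Big|\le\frac1K.$$
\end{thm}

The proof has an additive half and a multiplicative half. They are linked by a metric version of the \emph{arithmetical complexity} of a sequence, a notion introduced in \cite{AFF} and studied for multiplicative functions in \cite{BE}. An \emph{$R$-pattern} of $F:\mb N\to[-1,1]$ is an array
$$\big(F(a+b_1y_1+b_2y_2)\big)_{\mbf y\in[R]^2},$$
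where $a,b_1,b_2$ are non-negative integers, not all zero. For a function or a family of functions $\mc F$, let $\mc N(\mc F;R,\e)$ be the least size of an $\e$-net, in the supremum norm, for the set of all its $R$-patterns. We say that $\mc F$ is \emph{$(K,C)$-tame} if
$$\log\mc N(\mc F;R,\e)\le(K\e^{-1}\log R)^C\qquad(R\ge3,\ 0<\e\le1/2).$$
Functions on $\mb F_P$ are regarded as periodic functions on $\mb N$.

The additive half is an inverse theorem for arbitrary bounded functions.

\begin{thm}\label{INVERSE}
There is an absolute constant $C$ with the following property. Let $K\ge2$, $1\le k\le K$ and $\delta\ge1/K$, and let $P>K$ be prime. Let $\ell_0,\ldots,\ell_k$ be pairwise linearly independent integral linear forms in two variables, whose coefficient vectors have Euclidean norms $|\ell_j|\le K$. Let $F_0:\mb F_P\to[-1,1]$ and $F_1,\ldots,F_k:\mb F_P\to\mb U$, and let $\Psi$ be multi-affine. If
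\begin{equation}\label{TAU}
\tau(F_1,\ldots,F_k):=\E_{\mbf v\in\mb F_P^2}F_0(\ell_0(\mbf v))\,\Psi\big(F_1(\ell_1(\mbf v)),\ldots,F_k(\ell_k(\mbf v))\big)
\end{equation}
has absolute value at least $\delta$, then $\E_{z\in\mb F_P}F_0(z)D(z)\ge\delta/2$ for some $(K,C)$-tame function $D:\mb F_P\to[-1,1]$.
\end{thm}

The multiplicative half takes the place of orthogonality to nilsequences.

\begin{thm}\label{ORTH}
For each $0<\kappa<1$ and $C\ge1$ there are $c,K_0>0$ with the following property. Let $K$ be an integer with $K_0\le K\le(\log N)^c$. Let $f:\mb N\to[-1,1]$ be multiplicative and $\kappa$-balanced at every scale $Z\in[e^K,\sqrt N]$. Then $|\E_{n\in[N]}f(n)D(n)|\le K^{-C}$ for every $(K,C)$-tame $D:\mb N\to[-1,1]$.
\end{thm}

\begin{rem}
The proofs of Theorems \ref{GENERAL}--\ref{ORTH} use only classical tools. To check that $\lambda$ and $\mu$ are balanced we need one recent result, the non-existence of Landau--Siegel zeros \cite{OAI} (see also \cite{Guo}). It is used in Lemma \ref{BAL} and nowhere else.
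\end{rem}

\begin{rem}
Several of our devices have antecedents elsewhere. Lemma \ref{BILIN} is the matrix multiplicative weights argument, as used in \cite{ACHKN}, and is a relative of the lower bound for two-query locally decodable codes \cite{KdW}. The size of the set of dual functions of progressions was studied by Bri\"et and Gopi \cite{BG}, with savings that deteriorate as $k$ grows. Covering a set by repeated linearization is a standard way to bound the dimension of an invariant set of a compact map \cite{MP}. The comparison of a function of low entropy with its restrictions to multiples of primes, in Lemma \ref{SAMPLE} and Proposition \ref{PERIOD}, is in the spirit of Tao's entropy decrement argument \cite{Tao}.
\end{rem}

\subsection{Application: Sign Patterns in Long Arithmetic Progressions}
Taking $L_j(n,d)=n+(j-1)d$ in Theorem \ref{MAIN} gives the following.

\begin{cor}\label{APS}
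There is an absolute constant $C$ such that for all large $k$ and all integers $x\ge\exp(k^C)$,
$$\sum_{\mbf\epsilon\in\{-1,1\}^k}\Big|x^{-2}\big|\{n,d\le x:\lambda(n+(j-1)d)=\epsilon_j\ \forall j\}\big|-2^{-k}\Big|\le\frac1k.$$
In particular, all but at most $2^k/k$ of the sign patterns of length $k$ occur on a progression with $n,d\le x$.
\end{cor}

An argument through the $U^{k-1}$ norm needs $x$ to be doubly exponential in $k$.

\begin{rem}
Our error term is much larger than $2^{-k}$. We therefore do not show that a \emph{prescribed} pattern, such as the constant one, occurs in this range. The method also says nothing about systems that contain parallel forms.
\end{rem}

\subsection{Application: Chowla's Conjecture for Split Forms of Large Degree}
Theorem \ref{GENERAL} bounds the averages $M(x;\mbf f,\mbf L)$ as well.

\begin{cor}\label{CHOWLA}
Let $x$ and $\mbf L$ be as in Theorem \ref{MAIN}. If one of $f_1,\ldots,f_k:\mb N\to\mb U$ is $\lambda$ or $\mu$, then $|M(x;\mbf f,\mbf L)|\le(\log x)^{-c}$.
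\end{cor}

Taking every $f_j$ equal to $\lambda$, we obtain Chowla's conjecture for the polynomial $L_1\cdots L_k$, uniformly in degrees up to $(\log x)^c$.

\section{Auxiliary Results}
\subsection{A Technical Result for Theorem \ref{INVERSE}}
We will need to describe the values of many bilinear forms at one pair of vectors with few bits.

\begin{lem}\label{BILIN}
Let $(B_y)_{y\in\mc Y}$ be a finite family of bilinear forms on $\mb R^{n_1}\times\mb R^{n_2}$, each of norm at most $1$. Put $n:=n_1+n_2$ and let $0<\e<1$. The set of vectors $(B_y(u,v))_{y\in\mc Y}$ with $\|u\|,\|v\|\le1$ has an $\e$-net in the supremum norm of size $\exp(O(\e^{-2}\log n\log(2|\mc Y|)))$.
\end{lem}

\begin{proof}
Let $A_y$ be the symmetric $n\times n$ matrix with off-diagonal blocks $B_y$, $B_y^T$ and zero diagonal blocks. Put $w:=(u,v)/\sqrt2$ and $\rho:=ww^T+(1-\|w\|^2)I/n$. Then $\rho$ is positive semidefinite, $\tr\rho=1$, and $\tr(A_y\rho)=B_y(u,v)$.

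Start from $S_0:=0$ and write $\rho_i:=e^{S_i}/\tr e^{S_i}$. If $\pm\tr(A_y(\rho-\rho_i))>\e$ for some $y$ and some sign, put $S_{i+1}:=S_i\pm\frac\e2A_y$. Otherwise stop. By the Golden--Thompson inequality and the bound $e^t\le1+t+t^2$ for $|t|\le1$,
$$\log\tr e^{S_{i+1}}-\log\tr e^{S_i}\le\pm\tfrac\e2\tr(A_y\rho_i)+\tfrac{\e^2}4.$$
Thus $\log\tr e^{S_i}-\tr(S_i\rho)$ decreases by at least $\e^2/4$ at each step. It is non-negative and starts at $\log n$, so we stop within $4\e^{-2}\log n$ steps. The final vector $(\tr(A_y\rho_i))_y$ is determined by the sequence of indices and signs that was used.
\end{proof}

\subsection{Technical Results for Theorem \ref{ORTH}}
Here and in Section 4, $K$ is a large integer, and \emph{tame} means $(K,O(1))$-tame. Implied constants may depend on the tameness exponents of the given families. We write $T_qF(n):=F(qn)$, and $\omega(q)$ for the number of distinct prime factors of $q$. By a \emph{combination} of functions $F_i$ we mean a sum $\sum_ic_iF_i$ with real $c_i$ and $\sum_i|c_i|\le1$.

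\begin{lem}\label{CLOSURE}
Let $\mc F$ and $\mc F'$ be tame. Then the following families are tame:

i) $\mc F\cup\mc F'$, the products $FF'$, and the dilates $T_qF$, for $F\in\mc F$, $F'\in\mc F'$, $q\in\mb N$;

ii) the combinations of members of $\mc F$;

iii) the functions that agree on each interval $[2^i,2^{i+1})$ with some member of $\mc F$;

iv) the monotone functions $\mb N\to[0,1]$;

v) the functions $1_{(n,W)=1}$ with $\omega(W)\le K^{O(1)}$.
\end{lem}

\begin{proof}
Part i) is clear. For ii), Hoeffding's inequality shows that an $R$-pattern of a combination is within $\e/2$ of an average of $O(\e^{-2}\log R)$ arrays, each of which is zero or, up to sign, a pattern of $\mc F$.

The arguments in an $R$-pattern lie in $[S,RS]$, where $S=a+b_1+b_2$, so they meet $O(\log R)$ dyadic intervals. Moreover, half-planes cut out only $R^{O(1)}$ subsets of $[R]^2$. This gives iii), and it gives iv) after rounding to multiples of $\e$.

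For v), the set of $\mbf y\in[R]^2$ at which a given prime divides the argument is the intersection of $[R]^2$ with the coset that this set generates in $\mb Z^2$. That coset is generated by $O(\log R)$ of the points, since each new generator raises the rank or at least halves the covolume. So there are $R^{O(\log R)}$ possibilities for each prime dividing $W$.
\end{proof}

For $U\ge1$ define a probability measure on $\mb N$ by
$$\pi_U(n):=\zeta(1+1/U)^{-1}n^{-1-1/U},$$
and put
$$\beta_U(F;q):=|\E_{n\sim\pi_U}F(qn)-\E_{n\sim\pi_U}F(n)|.$$
The next lemma shows that a tame function is biased on the multiples of very few pairwise coprime integers.

\begin{lem}\label{SAMPLE}
Let $\mc F$ be tame. There is $C_0=O(1)$ such that the following holds for $0<\e\le1/K$, integers $m\ge\e^{-C_0}$ and $F\in\mc F$.

i) If $q_1,\ldots,q_m$ are pairwise coprime and have no prime factor $p\le m$, then
$$\frac1m\sum_{j\le m}\beta_U(F;q_j)\le\e+O\big(U^{-1}\log(mq_1\cdots q_m)\big).$$

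ii) If $q$ is a random positive integer with no prime factor $p\le m$, and $q'$ is an independent copy of $q$, then
$$\E\,\beta_U(F;q)\ll\e+m^2\,\mb P((q,q')>1)+mU^{-1}\E\log(2q).$$
\end{lem}

\begin{proof}
Put $q:=q_1\cdots q_m$ and $X:=m^2q$. Let $n\sim\pi_U$ and let $h$ be uniform in $[q]$. For $S\subseteq[m]$ put
$$w_S(n,h):=1_{n>X}\prod_{i\in S}q_i1_{q_i\mid n+ih}.$$
Since $(i,q_i)=1$, we have $\E_hw_S(n,h)\le1$ for every $n$.

Fix $j$, and substitute $z=n+jh$ in $\E\,w_S(n,h)F(n+jh)$. For $n>X$ we have $\pi_U(n)=(1+O(1/m))\pi_U(z)$. For $i\ne j$ the integer $i-j$ is invertible modulo $q_i$. Hence, for fixed $z$, the average over $h$ of the product in $w_S$ equals $q_j1_{q_j\mid z}$ if $j\in S$, and equals $1$ otherwise. The terms with $z\le2X$ contribute $O(U^{-1}\log X)$, and $q_j^{-1/U}=1+O(U^{-1}\log X)$. Therefore
$$\E\,w_S(n,h)F(n+jh)=O\Big(\frac1m+\frac{\log X}U\Big)+\begin{cases}\E F(q_jn)&\text{if }j\in S,\\ \E F(n)&\text{if }j\notin S.\end{cases}$$

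Let $s_j=\pm1$ be the sign of $\E F(q_jn)-\E F(n)$. Choose $S$ uniformly at random, and let $r_j$ be $1$ for $j\in S$ and $-1$ otherwise. Then
$$\frac1{2m}\sum_j\beta_U(F;q_j)\le\E_S\sup_{n,h}\Big|\frac1m\sum_jr_js_jF(n+jh)\Big|+O\Big(\frac1m+\frac{\log X}U\Big).$$
By Hoeffding's inequality the first term on the right is at most $\e/4+O(\sqrt{\log(2\mc N(\mc F;m,\e/4))/m})$. This proves i) when $C_0$ is large. For ii), apply i) to $m$ independent copies of $q$.
\end{proof}

\section{Proof of Theorem \ref{INVERSE}}
We keep $F_0$ fixed and replace $F_1,\ldots,F_k$ by an extremal system. Each $F_j$ is then a function of an average of the others. We use these equations to improve an approximation with error $\eta$ on a box to one with error about $\eta^2$ on a slightly larger box, at the cost of few bits. Nothing is known about $F_0$, but it enters only through bilinear expressions, to which Lemma \ref{BILIN} applies. All implied constants in this section are absolute.

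\subsection{An Extremal System}
A dilation of $\mb F_P$ does not change the set of patterns of a function. So we may assume that each $\ell_j$ has coprime coefficients. Changing the sign of $\Psi$ if necessary, we may also assume that $\tau\ge\delta$.

Replace $F_1,\ldots,F_k$ by $\mb U$-valued functions that maximize
$$\tau(F_1,\ldots,F_k)-\frac\delta{2k}\sum_{1\le j\le k}\E_{z\in\mb F_P}|F_j(z)|^2.$$
For these we have $\tau\ge\delta/2$. Identify $\mb C$ with $\mb R^2$ and let $\nabla_j$ be the gradient in the $j$th variable. Since $\Psi$ is multi-affine and bounded by $1$, all of its mixed derivatives in unit directions are bounded by $1$.

For $0\le j\le k$ choose a basis $\mbf u_j,\mbf w_j$ of $\mb Z^2$ with $\ell_j(\mbf u_j)=1$ and $\ell_j(\mbf w_j)=0$. With $\mbf v=z\mbf u_j+h\mbf w_j$ and $\mbf F:=(F_i(\ell_i(\mbf v)))_{1\le i\le k}$, put
$$\Phi_j(z,h):=\begin{cases}\Psi(\mbf F)&\text{if }j=0,\\ F_0(\ell_0(\mbf v))\nabla_j\Psi(\mbf F)&\text{if }j\ge1,\end{cases}\qquad D_j(z):=\E_{h\in\mb F_P}\Phi_j(z,h).$$
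Then $\E F_0D_0=\tau\ge\delta/2$, and it remains to prove that $D:=D_0$ is tame.

For $j\ge1$, the quantity $\tau$ is an affine function of $F_j$ with gradient $D_j$. Maximality therefore gives
\begin{equation}\label{FIXED}
F_j=\Pi(k\delta^{-1}D_j)\qquad(1\le j\le k),
\end{equation}
where $\Pi$ is the nearest point projection onto $\mb U$. Note that $\Pi$ is $1$-Lipschitz and that $k\delta^{-1}\le K^2$.

\subsection{Localization to Boxes}
Put $\theta:=1/(4K^5)$. For $M\ge1/\theta$ let
$$Z_j(M):=\{\mbf y\in\mb Z^6:\|\mbf y\|_\infty\le|\ell_j|M\}.$$

\begin{lem}\label{BOX}
For each $0\le j\le k$ and $\mbf y\in Z_j((1+\theta)M)$ there is a cube $\mc B=\mc B_{j,M}(\mbf y)\subset\mb Z^6$ of side $\lfloor\theta M\rfloor$ such that
$$\mbf z_i:=\ell_i(\mbf u_j)\mbf y+\ell_i(\mbf w_j)\mbf h\in Z_i(M)\qquad(\mbf h\in\mc B,\ i\ne j).$$
\end{lem}

\begin{proof}
We treat each coordinate $y$ of $\mbf y$ separately. The points $y\mbf u_j+h\mbf w_j$ lie on the line $\ell_j=y$ and are spaced $|\ell_j|\le K$ apart. Choose $\lfloor\theta M\rfloor$ consecutive ones within $\theta MK$ of the point of this line nearest to the origin. The angle between $\ell_i$ and $\ell_j$ has sine at least $K^{-2}$. So at each chosen point,
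$$|\ell_i(y\mbf u_j+h\mbf w_j)|\le|\ell_i|M\big((1+\theta)(1-\tfrac12K^{-4})+\theta K\big)\le|\ell_i|M.\qedhere$$
\end{proof}

We fix these cubes once and for all. Given $\mbf y$, any one of the $\mbf z_i$ determines $\mbf h$. Any two of the $\mbf z_i$ determine both $\mbf y$ and $\mbf h$. All of the boxes involved have size within a factor $K^{O(1)}$ of $M^6$. Hence, for non-negative functions $r,r'$ and distinct $i,i'\ne j$,
\begin{align}
\E_{\mbf h\in\mc B}\,r(\mbf z_i)&\le K^{O(1)}\E_{Z_i(M)}r,\label{ONE}\\
\E_{\mbf y}\E_{\mbf h\in\mc B}\,r(\mbf z_i)r'(\mbf z_{i'})&\le K^{O(1)}(\E_{Z_i(M)}r)(\E_{Z_{i'}(M)}r'),\label{TWO}
\end{align}
where in \eqref{TWO} the variable $\mbf y$ runs over $Z_j((1+\theta)M)$.

Now fix $R$ and $\e$. Put $\eta:=\e K^{-C_1}$, with $C_1$ a large absolute constant, and $M_\nu:=(1+\theta)^\nu\eta^{-10}$. Let $I$ be least with $M_I\ge R^4M_0$, so that $I\ll K^5\log R$. We may assume that $M_I\le P$, since $D$ has at most $P^3$ patterns in any case.

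Given $a,b_1,b_2\in\mb F_P$, choose $\mbf\xi\in\mb F_P^3$ uniformly at random and define $\phi:\mb Z^6\to\mb F_P$ by
$$\phi(\mbf y):=b_1y_1+b_2y_2+ay_3+\xi_1y_4+\xi_2y_5+\xi_3y_6.$$
The corresponding $R$-pattern of $D$ is the restriction of $D\circ\phi$ to the set $\mc T:=[R]^2\times\{(1,0,0,0)\}$. Put
$$\Delta_{j,M}(\mbf y):=\big|D_j(\phi(\mbf y))-\E_{\mbf h\in\mc B_{j,M}(\mbf y)}\Phi_j(\phi(\mbf y),\phi(\mbf h))\big|.$$

Let $M\le P$. For all but a proportion $O(1/(\theta M))$ of the pairs $\mbf h,\mbf h'\in\mc B$, the last three coordinates of $\mbf h$ and of $\mbf h'$ are linearly independent over $\mb F_P$ modulo those of $\mbf y$. For such a pair, $(\phi(\mbf h),\phi(\mbf h'))$ is uniform in $\mb F_P^2$ and independent of $\phi(\mbf y)$. Expanding the square, we get $\E_{\mbf\xi}\Delta_{j,M}(\mbf y)^2\ll1/(\theta M)$. It follows that the left side of
\begin{equation}\label{ADM}
\sum_{1\le j\le k}\sum_{0\le\nu<I}\E_{\mbf y\in Z_j(M_{\nu+1})}\Delta_{j,M_\nu}(\mbf y)+\sum_{\mbf y\in\mc T}\Delta_{0,M_I}(\mbf y)\le\eta^2
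\end{equation}
has expectation at most $K^{O(1)}\eta^5$. Call $\phi$ \emph{admissible} if \eqref{ADM} holds. We have shown that every $R$-pattern of $D$ comes from an admissible $\phi$.

\subsection{The Covering Argument}
\begin{lem}\label{COVER}
For $0\le\nu\le I$ there is a set $\mc G_\nu$ of tuples $\mbf g=(g_1,\ldots,g_k)$, with $g_j:Z_j(M_\nu)\to\mb U$, such that
$$\log|\mc G_\nu|\le(\nu+1)(\eta^{-1}\log R)^{O(1)},$$
and such that for every admissible $\phi$ some $\mbf g\in\mc G_\nu$ satisfies
\begin{equation}\label{APPROX}
\E_{Z_j(M_\nu)}|F_j\circ\phi-g_j|\le\eta\qquad(1\le j\le k).
\end{equation}
\end{lem}

\begin{proof}
For $\nu=0$ the boxes contain $\eta^{-O(1)}$ points in all, and we take all tuples with values in an $\eta$-net of $\mb U$.

Suppose that $\mc G_\nu$ has been constructed. Fix $\mbf g\in\mc G_\nu$, and consider the admissible $\phi$ that satisfy \eqref{APPROX}. Put $u:=F_0\circ\phi$ on $Z_0(M_\nu)$ and $r_i:=F_i\circ\phi-g_i$ on $Z_i(M_\nu)$. Let $j\ge1$ and $\mbf y\in Z_j(M_{\nu+1})$. The function $\nabla_j\Psi$ does not depend on the $j$th variable, and we expand it about the point $\mbf g^*:=(g_i(\mbf z_i))_{i\ne j}$. This gives
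\begin{align*}
\E_{\mbf h}\Phi_j(\phi(\mbf y),\phi(\mbf h))={}&\E_{\mbf h}\,u(\mbf z_0)\nabla_j\Psi(\mbf g^*)+\sum_i\E_{\mbf h}\,u(\mbf z_0)\nabla_i\nabla_j\Psi(\mbf g^*)r_i(\mbf z_i)\\
&+O\Big(\sum_{i<i'}\E_{\mbf h}|r_i(\mbf z_i)||r_{i'}(\mbf z_{i'})|\Big),
\end{align*}
where $\mbf h\in\mc B_{j,M_\nu}(\mbf y)$ and $i,i'\notin\{0,j\}$. There are no terms with $i=i'$ because $\Psi$ is multi-affine. By \eqref{TWO} and \eqref{APPROX}, the error term has average at most $K^{O(1)}\eta^2$ over $\mbf y$.

Each real coordinate of each main term is a bilinear form in $(u,1)$ or in $(u,r_i)$. Its coefficients depend on $\mbf g$ and $\mbf y$, but not on $\phi$. By \eqref{ONE} and the Cauchy--Schwarz inequality, its norm with respect to the normalized $\ell^2$ norms is at most $K^{O(1)}$. Since $|u|\le1$ and $|r_i|\le2$, Lemma \ref{BILIN} applies to each of these $O(k^2)$ families of forms, indexed by $\mbf y$. We obtain a list of size $\exp((\eta^{-1}\log R)^{O(1)})$, depending only on $\mbf g$, one member of which gives all of the main terms to within $\eta^2$.

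By \eqref{ADM}, this member determines each $D_j\circ\phi$ on $Z_j(M_{\nu+1})$ with mean error at most $K^{O(1)}\eta^2$. Applying \eqref{FIXED}, we get $\mb U$-valued approximations to the $F_j\circ\phi$ with mean error at most $K^{O(1)}\eta^2\le\eta$. Let $\mc G_{\nu+1}$ consist of all of the tuples that arise in this way.
\end{proof}

Finally, let $\phi$ be admissible and let $\mbf g\in\mc G_I$ satisfy \eqref{APPROX}. By \eqref{ADM} and \eqref{ONE}, every $\mbf y\in\mc T$ satisfies
$$\big|D(\phi(\mbf y))-\E_{\mbf h\in\mc B_{0,M_I}(\mbf y)}\Psi(g_1(\mbf z_1),\ldots,g_k(\mbf z_k))\big|\le K^{O(1)}\eta\le\e.$$
Thus $\log\mc N(D;R,\e)\le\log|\mc G_I|\le(K\e^{-1}\log R)^{O(1)}$. This proves Theorem \ref{INVERSE}.

\section{Proof of Theorem \ref{ORTH}}
Suppose that $|\E_{n\in[N]}f(n)D(n)|>K^{-C}$. We first show that $f$ correlates with a nearly multiplicative sign function $\psi$ that has few patterns. We then show that such a function is nearly periodic, which contradicts the assumption that $f$ is balanced.

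Put $V:=K^B$, where $B$ is a large constant to be chosen at the end in terms of $C$ and $\kappa$. We assume that $K$ and $1/c$ are large in terms of $B$ and $C$. \emph{Implied constants in this section may depend on $C$, but not on $B$.}

\subsection{Construction of a Sign Function}
Given a positive integer $W$, call $q$ \emph{regular} if $q\le e^{KV}$, $(q,W)=1$ and $\omega(q)\le K$. Divisors of regular integers are regular.

\begin{prop}\label{SIGN}
There are an integer $W$ with $\omega(W)\le K^{O(1)}$ and a tame function $\Gamma$ with the following properties. Let $\psi(q)$ be the sign of $\Gamma(q)$ if $q$ is regular, and $0$ otherwise.

i) For every regular $q$ we have $|\Gamma(q)|\ge K^{-O(1)}$.

ii) For every regular $q$, we have $\psi(pq)=\psi(p)\psi(q)$ for all but $K^{O(1)}$ of the primes $p$ for which $pq$ is regular.

iii) We have $|\E_{n\sim\pi_V}f(n)\psi(n)|\ge K^{-O(1)}$.
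\end{prop}

\begin{proof}
We use the parameters
$$\delta:=K^{-2C-2},\quad\gamma:=\delta/K,\quad\e:=\gamma^{C_1},\quad Y:=\e^{-C_2},\quad U:=(YV)^{C_3}.$$
Each $C_i$ is large in terms of $C$ and of its predecessors, and none depends on $B$. Write $\pi:=\pi_{\log N}$. Inner products and norms are those of the real spaces $L^2(\pi)$ and $L^2(\pi\times\pi)$.

\emph{Step 1: passage to the measure $\pi$.} By Lemma \ref{CLOSURE} we may assume that $D$ vanishes outside $[N]$. Put $\theta:=K^{-C-1}$ and $w(u):=(1+|\{p>N^\theta:p\mid u\}|)^{-1}$. Only $O(\theta N)$ integers up to $N$ have no prime factor above $N^\theta$ (see \cite[Chapter III.5]{Ten}), or have a repeated one. Ramar\'e's identity therefore gives
$$\sum_uf(u)w(u)\sum_{p>N^\theta}f(p)D(pu)=\sum_nf(n)D(n)+O(\theta N).$$
With a small absolute constant $c_0>0$, put
$$D_1(u):=c_0\theta\,\frac{\log N}N\,u^{1+1/\log N}\sum_{p>N^\theta}f(p)D(pu).$$
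For $u\in[2^i,2^{i+1})$ the sum may be restricted to the primes in $(N^\theta,N/2^i]$, of which there are $O(N/(2^i\theta\log N))$. Hence $D_1$ is tame by Lemma \ref{CLOSURE}, and $|\E_\pi fwD_1|\ge2\delta$.

We now replace $f(p^\nu)$ by $f(p)^\nu$ for all $p>Y$. This changes the last average, and the one in iii), by $O(1/Y)$. Thus
\begin{equation}\label{CORR}
|\E_\pi fwD_1|\ge\delta,
\end{equation}
and $f(nu)=f(n)f(u)$ whenever all prime factors of $n$ exceed $Y$. Let $\mc F$ be the tame family of all combinations of dilates of $D_1$.

\emph{Step 2: random dilations.} For a summable sequence $\mbf a'=(a'_p)$ of non-negative numbers, let $\Po(\mbf a')$ be the law of $\prod_pp^{N_p}$, where the $N_p$ are independent Poisson variables with means $a_p'$. We write $*$ for multiplicative convolution. Put
$$a_p:=p^{-1-1/U}1_{p>Y},\qquad\sigma_s:=\Po(s\mbf a),\qquad\mc U_sF:=\E_{n\sim\sigma_s}f(n)T_nF.$$
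Then $\sigma_s*\sigma_{s'}=\sigma_{s+s'}$ and $\mc U_s\mc U_{s'}=\mc U_{s+s'}$.

Call a random integer $n$ \emph{light} if its law is $\Po(\mbf a')$ with $a_p'\le a_p/\e$ for all $p$. In that case $\E\log n\ll U/\e$, and two independent copies of $n$ have a common factor with probability at most $\e^{-2}/Y$. Lemma \ref{SAMPLE} ii) shows that for light $n$,
\begin{equation}\label{ISO}
\E\big|\langle T_nF,T_nF'\rangle-\langle F,F'\rangle\big|\ll\e\qquad(F,F'\in\mc F).
\end{equation}
In particular, $\|\E f(n)T_nF\|^2\le\|F\|^2+O(\e)$.

We claim that
\begin{equation}\label{TYPEII}
\|\mc U_1D_1\|\ge\gamma.
\end{equation}
Since $U\le\log N$, the Euler product shows that $\pi=\sigma_1*\varrho$ for a probability measure $\varrho$. For $n\sim\sigma_1$ we have $w(nu)=w(u)$ unless $n>N^\theta$, which has probability $O(U/(\theta\log N))$. So \eqref{CORR} and the Cauchy--Schwarz inequality give $\E_\varrho\Theta\gg\delta^2$, where $\Theta:=(\mc U_1D_1)^2$.

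To pass from $\varrho$ to $\pi$, put $Y':=U^{C_4}$ with $C_4$ large. Factor $\sigma_1=\sigma'*\sigma''$ according to the primes $p\le Y'$ and $p>Y'$. Then $\sigma'(1)\gg\log Y/\log Y'\ge K^{-1/2}$. As $\Theta\ge0$, we get $\E_{\varrho*\sigma'}\Theta\gg\delta^2K^{-1/2}$. The convolution inverse of $\sigma''$ is the signed measure $e^{2\Lambda}\lambda(d)\sigma''(d)$, where $\Lambda:=\sum_{p>Y'}a_p\le\log(U+1)$, and its total mass is $1$. Since $\pi=(\varrho*\sigma')*\sigma''$, it follows that
$$|\E_{\varrho*\sigma'}\Theta-\E_\pi\Theta|\ll U^2\,\E_{d\sim\sigma''}\beta_{\log N}(\Theta;d)\ll U^{-1}.$$
The last bound is Lemma \ref{SAMPLE} ii) with $U^{-3}$ in place of $\e$. This proves \eqref{TYPEII}.

Put $\eta:=10^{-6}$, and let $1/t$ be the least power of $2$ that is at least $\eta^{-1}\log(1/\gamma)$. Note that $4^{-1/t}\ge\gamma^{O(1)}$, with an absolute exponent. By \eqref{TYPEII} and the pigeonhole principle, some $G:=\mc U_{it}D_1$ with $0\le i<1/t$ satisfies
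\begin{equation}\label{EIGEN}
\|\mc U_tG\|\ge e^{-\eta}g,\qquad\text{where }g:=\|G\|.
\end{equation}
By \eqref{ISO} and \eqref{TYPEII} we have $g\ge\gamma/2$. Define
$$\Gamma(q):=\langle T_qG,G\rangle=\E_{u\sim\pi}G(u)G(uq).$$
This is a combination of dilates of $G$, so it is tame.

\emph{Step 3: choice of $W$.} Let $H_{u,u'}(n)$ equal $G(nu)G(nu')$ if $n$ has no prime factor $p\le Y$, and $0$ otherwise. Put
$$\beta(q):=\beta_{\log N}(G^2;q)+\beta_{\log N}((\mc U_tG)^2;q)+\E_{u,u'\sim\pi}\beta_U(H_{u,u'};q).$$
The functions here lie in one tame family. We apply Lemma \ref{SAMPLE} i) to it with an integer $m$ such that $Y\le m\le Y^{O(1)}$, chosen independently of $C_3$.

Consider the integers $q\le e^{KV}$ that have $\omega(q)\le K$, have no prime factor $p\le m$, and satisfy $\beta(q)>4\e$. Since $C_3$ is large, no $m$ of them are pairwise coprime. Take a maximal pairwise coprime collection of them, and let $W$ be its product multiplied by $m!$. Then $\omega(W)\le K^{O(1)}$, and
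\begin{equation}\label{REG}
\beta(q)\le4\e\quad\text{for every regular }q.
\end{equation}

\emph{Step 4: proof of i).} Fix a regular $q$ and put
$$X:=T_qG\otimes T_qG-G\otimes G.$$
We show that $X$ is small. Let $T_n$ act on both variables of a function of $(u,u')$, and put $\mc V_s:=\E_{n\sim\sigma_s}T_n$. By bilinearity, \eqref{ISO} extends to combinations of tensors $F\otimes F'$ with $F,F'\in\mc F$.

The measure $\sigma_1$ is within $O(1/Y)$ in total variation of $\pi_U$ conditioned on having no prime factor $p\le Y$. That event has probability $\gg1/\log Y$. As $|X|\le2$, the third term in \eqref{REG} gives
\begin{equation}\label{SMALL}
\|\mc V_1X\|^2\ll\e\log Y\le\e^{1/2}.
\end{equation}

Next, for $s\le1$ we have
\begin{equation}\label{CONVEX}
\|\mc V_sX\|^2\le\|X\|\,\|\mc V_{2s}X\|+O(\e^{1/2}).
\end{equation}
To see this, put $X':=\mc V_sX$ and $r:=\lfloor1/\e\rfloor$. Take independent $n_1,\ldots,n_r\sim\sigma_s$, with product $n$. Applying \eqref{ISO} to the light integers $n/n_i$, conditionally on $n_i$, we get
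$$\|X'\|^2=\frac1r\sum_i\E\langle T_{n_i}X,X'\rangle=\E\Big\langle T_nX,\frac1r\sum_iT_{n/n_i}X'\Big\rangle+O(\e).$$
We have $\E\|T_nX\|^2=\|X\|^2+O(\e)$. For $i\ne j$, removing the light factor $n/(n_in_j)$ gives $\E\langle T_{n/n_i}X',T_{n/n_j}X'\rangle=\|\mc V_sX'\|^2+O(\e)$. The Cauchy--Schwarz inequality now yields \eqref{CONVEX}.

Finally, consider the seminorm defined by
$$v(X_0)^2:=\E_{n\sim\sigma_t}\|T_nX_0-\mc V_tX_0\|^2.$$
For the tensors considered here, \eqref{ISO} gives $v(X_0)^2=\|X_0\|^2-\|\mc V_tX_0\|^2+O(\e)$. Since $|f|\le1$, we also have
$$\|\mc V_t(F\otimes F)\|^2=\E_{n,n'\sim\sigma_t}\langle T_nF,T_{n'}F\rangle^2\ge\|\mc U_tF\|^4.$$
By \eqref{EIGEN} and the first two terms in \eqref{REG}, it follows that $v(F\otimes F)^2\le5\eta g^4$ for $F=G$ and for $F=T_qG$. Hence $v(X)^2\le20\eta g^4$.

Suppose that $\|X\|\ge g^2/100$. Then $\|\mc V_tX\|\ge\|X\|/2$. Since $C_1$ is large, induction with \eqref{CONVEX} gives $\|\mc V_sX\|\ge2\cdot4^{-s/t}\|X\|$ for $s=t,2t,4t,\ldots,1$. At $s=1$ this contradicts \eqref{SMALL}. So $\|X\|<g^2/100$.

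As $\|X\|^2=2g^4-2\Gamma(q)^2+O(\e)$, we conclude that $|\Gamma(q)|\ge0.999g^2$. This proves i). It also shows that $E_q:=T_qG-\psi(q)G$ satisfies
\begin{equation}\label{NEAR}
\|E_q\|\le g/10\quad\text{for every regular }q.
\end{equation}

\emph{Step 5: proof of ii).} If $qq'$ is regular then
$$(\psi(qq')-\psi(q)\psi(q'))G=T_{q'}E_q+\psi(q)E_{q'}-E_{qq'}.$$
By \eqref{NEAR}, the inequality $\psi(qq')\ne\psi(q)\psi(q')$ thus forces $\|T_{q'}E_q\|\ge g$, and hence $\beta_{\log N}(E_q^2/4;q')\gg\gamma^2$. The functions $E_q^2/4$ lie in one tame family. For fixed $q$, Lemma \ref{SAMPLE} i) shows that this happens for only $K^{O(1)}$ primes $q'\le e^{KV}$, which is ii). By \eqref{ISO}, it happens for a light random $q'$ with probability $O(\e/\gamma^2)$.

\emph{Step 6: proof of iii).} Put $a_p':=p^{-1-1/V}1_{p\nmid W}$, so that $a_p'\le a_p$, and let $\nu_s:=\Po(s\mbf a')$. For $q\sim\nu_s$ with $s\le1$ we have $\E q^{1/(2V)}\ll1$ and $\E2^{\omega(q)}\ll V$. So $q$ is regular with probability $1-O(e^{-K/2})$.

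Let $G^*:=\E_{q\sim\nu_t}f(q)T_qG$. Then $\mc U_tG=\E f(n)T_nG^*$ for a light $n$, so $\|G^*\|\ge0.9g$ by \eqref{ISO} and \eqref{EIGEN}. With \eqref{NEAR} this gives $|\E_{\nu_t}f\psi|\ge1/2$. A sample from $\nu_1$ is a product of $1/t$ independent samples from $\nu_t$. By Step 5,
$$\E_{\nu_1}f\psi=(\E_{\nu_t}f\psi)^{1/t}+O(\e/(t\gamma^2)),$$
and so $|\E_{\nu_1}f\psi|\ge4^{-1/t}$. The measure $\nu_1$ is within $O(1/Y)$ of $\pi_V$ conditioned on $(n,W)=1$. This event has probability $\gg1/\log K$, and $\psi$ vanishes outside it. This proves iii), for the original $f$ as well.
\end{proof}

\subsection{Near Periodicity of the Sign Function}
The pigeonhole principle gives two linear forms along which $\psi$ agrees on a small box. Multiplicativity carries this agreement to the multiples of a prime in a larger box. Since $\psi$ has few patterns, these multiples are representative of the whole box, and we can iterate.

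\begin{prop}\label{PERIOD}
There are integers $d$ and $J$, with $1\le d\le J$ and $e^K\le J\le\exp(K^{O(1)})$, such that the following holds. If $J^{10}\le Z\le e^{KV/2}$ and $0\le h\le Z/J^3$, then $\psi(z+dh)=\psi(z)$ for all but $O(e^{-K/4}Z)$ integers $z\in[Z]$.
\end{prop}

\begin{proof}
By Proposition \ref{SIGN} i) and Lemma \ref{CLOSURE} v), for each $R\ge3$ there is a list $\mc L(R)$ of at most $\exp((K\log R)^{O(1)})$ arrays with entries in $\{0,\pm1\}$ and with the following property. Every $R$-pattern of $\psi$ whose arguments are at most $e^{KV}$ agrees with a member of $\mc L(R)$, except where the argument has more than $K$ distinct prime factors.

Put $Q:=\lceil e^K\rceil$, and choose a positive integer $s\le K^{O(1)}$ with $|\mc L(2Q)|^2\le e^s$. Put
$$R_0:=Q^{10s},\qquad J:=R_0|\mc L(R_0)|,\qquad R_1:=e^{KV/2}.$$
As $B$ is large, all arguments of $\psi$ below are at most $e^{KV}$.

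For $J/2<n\le J$ let $\mc E_n:=\{\mbf y\in\mb N^2:\omega(y_1n+y_2)\ge K\}$. If $y_1\le R$ is fixed while $n$ and $y_2\in[R]$ are random, then $y_1n+y_2$ takes each value in $[y_1J+R]$ with probability $O(1/(y_1J+R))$. Since $\sum_{z\le Z}2^{\omega(z)}\ll Z\log Z$, the density of $\mc E_n$ in $[R]^2$ is $O(2^{-K}\log(RJ))$ on average over $n$. Sum this over dyadic $R$. We find that for at least half of the $n$, this density is at most $e^{-K/2}$ for all $1\le R\le R_1$.

Two of these integers, $n<n'$, give the same member of $\mc L(R_0)$ for the array $(\psi(y_1n+y_2))_{\mbf y\in[R_0]^2}$. Put $\mc E:=\mc E_n\cup\mc E_{n'}$, and let
$$\Theta(\mbf y):=1_{\psi(y_1n+y_2)\ne\psi(y_1n'+y_2)},\qquad\rho(R):=\E_{\mbf y\in[R]^2}\Theta(\mbf y).$$
Then $\rho(R)\le2e^{-K/2}$ for $1\le R\le R_0$. Let $\mc P$ be the set of primes in $[Q,2Q]$ that do not divide $W$. We claim that
\begin{equation}\label{RECUR}
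\rho(R)\le\E_{p\in\mc P}\,\rho(R/p)+O(e^{-K/3})\qquad(R_0\le R\le R_1).
\end{equation}

For $\vartheta:[2Q]^2\to\{0,1\}$ put
$$\Delta_p(\vartheta,\mbf x):=\E_{\mbf y\in[2Q]^2}\,\vartheta(\mbf y)\big(p^21_{\mbf x+\mbf y\in p\mb Z^2}-1\big).$$
As a function of $\mbf x$ this is periodic modulo $p$, has mean zero, and is bounded by $4$. Expand the $2s$th moment of $\E_p\Delta_p(\vartheta,\mbf x)$ over $\mbf x\in[R]^2$. Each term has period at most $(2Q)^{2s}$. So, up to an error $O((8Q)^{2s}/R)$, the moment is that of an average of independent variables, and it is therefore at most $(O(s)/|\mc P|)^s$.

Let $\mc S$ be the set of functions $\vartheta$ that record where two members of $\mc L(2Q)$ differ. Since $|\mc S|\le e^s$, H\"older's inequality gives
\begin{equation}\label{CONC}
\E_{\mbf x\in[R]^2}\max_{\vartheta\in\mc S}|\E_{p\in\mc P}\Delta_p(\vartheta,\mbf x)|\ll\sqrt{s/|\mc P|}\ll e^{-K/3}.
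\end{equation}
For each $\mbf x$, some $\vartheta_{\mbf x}\in\mc S$ agrees with $\Theta(\mbf x+\cdot)$ except at points where one of the two arguments has more than $K$ distinct prime factors. These points lie in $\mc E$, and those among them in $p\mb Z^2$ lie in $p\mc E$. The boundary of $[R]^2$ contributes $O(Q^3/R)$, so
$$\E_{\mbf x\in[R]^2}\Delta_p(\vartheta_{\mbf x},\mbf x)=\E_{\mbf y\in[R/p]^2}\Theta(p\mbf y)-\rho(R)+O(e^{-K/2}).$$
For $\mbf y\notin\mc E$, Proposition \ref{SIGN} ii) gives $\Theta(p\mbf y)=\Theta(\mbf y)$ for all but $K^{O(1)}$ primes $p\in\mc P$. Together with \eqref{CONC}, this proves \eqref{RECUR}. Iterating at most $V$ times, we get $\rho(R)\le e^{-K/4}$ for all $1\le R\le R_1$.

Now put $d:=n'-n$ and $R:=Z/n$. The translation $\mbf y\mapsto\mbf y+h(-1,n')$ fixes $y_1n'+y_2$ and adds $dh$ to $z:=y_1n+y_2$. It moves only a proportion $O(1/J)$ of $[R]^2$ out of $[R]^2$. Hence $\psi(z+dh)=\psi(z)$ for all but a proportion $O(e^{-K/4})$ of the $\mbf y\in[R]^2$. Every integer $z$ with $R+n<z\le Z$ arises from $\gg R^2/Z$ such $\mbf y$, and there are $O(Z/J)$ smaller $z$. The proposition follows.
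\end{proof}

\begin{proof}[Proof of Theorem \ref{ORTH}]
Choose $B$ so large that $V^{\kappa/2}\ge10\log J$. Let $e^{\sqrt V}\le Z\le e^{KV/2}$. By Proposition \ref{PERIOD},
$$\E_{z\in[Z]}f(z)\psi(z)=\E_{z\in[Z]}\,\psi(z)\,\E_{h\in[Z/J^3]}f(z+dh)+O(e^{-K/4}).$$
The inner progression lies in $[2Z]$ and has at least $2Z/J^4$ terms. We have $e^K\le2Z\le\sqrt N$, so $f$ is $\kappa$-balanced at scale $2Z$. The right side is therefore $O(V^{-\kappa/2})$.

Now apply partial summation, using the trivial bound for the remaining $Z$. We get
$$\E_{n\sim\pi_V}f(n)\psi(n)\ll V^{-\kappa/2}+V^{-1/2}+e^{-K/2}\ll K^{-B\kappa/2}.$$
The exponent in Proposition \ref{SIGN} iii) does not depend on $B$. For large $B$ we have a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{MAIN} and \ref{GENERAL}}
\begin{proof}[Proof of Theorem \ref{GENERAL}]
Suppose that the average exceeds $1/K$ in absolute value. We first reduce to two variables. Choose $\mbf u,\mbf w\in[K^3]^l$ such that the forms
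$$\ell_j(s,t):=L_j(s\mbf u+t\mbf w)-L_j(\mbf 0)\qquad(0\le j\le k)$$
are pairwise linearly independent. This is possible because the product of their pairwise determinants is a non-zero polynomial in $\mbf u,\mbf w$ of degree less than $K^3$. Both coefficients of each $\ell_j$ lie in $[K^5]$. So the system remains pairwise independent when we add $\ell_{k+1}:=s$ and $\ell_{k+2}:=t$.

Put $S:=\lfloor x/K^7\rfloor$. For $s,t\in[S]$, replacing $\mbf n$ by $\mbf n+s\mbf u+t\mbf w$ changes the average by $O(K^{-3})$. Hence there is $\mbf n_0\in[x]^l$ such that, with $c_j:=L_j(\mbf n_0)$,
$$\Big|\E_{s,t\in[S]}f(c_0+\ell_0(s,t))\,\Psi\big((g_j(c_j+\ell_j(s,t)))_{1\le j\le k}\big)\Big|\ge\frac1{2K}.$$

Take a prime $P\in[K^3x,2K^3x]$, which exceeds all of these arguments, and identify $\mb F_P$ with $[P]$. Put $F_0(z):=f(c_0+z)$ and $F_j(z):=g_j(c_j+z)$, with addition modulo $P$, and put $F_{k+1}=F_{k+2}:=1_{[S]}$. Replace $\Psi$ by $\Psi(z_1,\ldots,z_k)\,\mathrm{Re}(z_{k+1})\,\mathrm{Re}(z_{k+2})$. The average \eqref{TAU} then has absolute value at least $K^{-22}$.

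Apply Theorem \ref{INVERSE} with $K^{22}$ in place of $K$, and translate the resulting function by $c_0$. We obtain a $(K,C)$-tame function $D$, with $C\ge23$ absolute, such that $\E_{n\in[P]}f(n)D(n)\ge K^{-22}/2$. Since $\sqrt P\le x$, this contradicts Theorem \ref{ORTH}.
\end{proof}

\begin{lem}\label{BAL}
The functions $\lambda$ and $\mu$ are $\frac13$-balanced at every sufficiently large scale.
\end{lem}

\begin{proof}
By \cite{OAI} (see also \cite{Guo}), there is an absolute constant $c_1>0$ such that every real zero $\beta\in(0,1)$ of the $L$-function of a primitive real character of conductor $q\ge3$ satisfies $(1-\beta)\log q\ge c_1$. The classical zero-free region thus holds without exception. The usual contour integration (see \cite[Section 11.3]{MV}) then gives
$$\sum_{n\le X}f(n)\chi(n)\ll X\exp(-c_2\sqrt{\log X})\qquad(f\in\{\lambda,\mu\}),$$
uniformly over characters of modulus at most $\exp(\sqrt{\log X})$.

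A progression in $[Z]$ with at least $Z\exp(-(\log Z)^{1/3})$ terms is the intersection of an interval with a class $a$ modulo some $q\le2\exp((\log Z)^{1/3})$. Remove the factor $(a,q)$ and expand in characters. The sum of $f$ over the progression is then seen to be $O(Z\exp(-c_3\sqrt{\log Z}))$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $c'$ be the constant in Theorem \ref{GENERAL} for $\kappa=1/3$. Put $K:=\lfloor(\log x)^{c'}\rfloor$ and $c:=c'/3$. Let $X_j:=\lambda(L_j(\mbf n))$, with $\mbf n$ uniform in $[x]^l$. Replace $X_k,X_{k-1},\ldots,X_1$ in turn by independent uniform signs. By the triangle inequality, the sum in the theorem is at most
$$\sum_{1\le j\le k}\E\big|\E(X_j\mid X_1,\ldots,X_{j-1})\big|=\sum_{1\le j\le k}\E\,X_j\Psi_j(X_1,\ldots,X_{j-1})$$
for suitable $\Psi_j:\{-1,1\}^{j-1}\to\{-1,1\}$. The multilinear extension of $\Psi_j$, evaluated at the real parts of its arguments, is a multi-affine map $\mb U^{j-1}\to[-1,1]$. By Lemma \ref{BAL} and Theorem \ref{GENERAL}, the sum is at most $k/K\le(\log x)^{-c}$.
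\end{proof}

\begin{proof}[Proof of Corollary \ref{CHOWLA}]
Suppose that $f_k\in\{\lambda,\mu\}$. Apply Theorem \ref{GENERAL} with $K$ as above, with $f_k$ and $L_k$ in the roles of $f$ and $L_0$, and with $\Psi:=\mathrm{Re}(e^{i\alpha}z_1\cdots z_{k-1})$. Here $\alpha$ is chosen so that $e^{i\alpha}M(x;\mbf f,\mbf L)\ge0$.
\end{proof}

\end{document}
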